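# On quantitative differentiation in metric spaces with a Poincaré inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** To each dyadic cube of a complete doubling space with a Poincaré inequality we attach at most $N$ Lipschitz coordinates, where $N$ is the integer part of the Assouad dimension. Every Lipschitz function satisfies a Dorronsoro-type Carleson estimate in these coordinates. This is a quantitative form of Cheeger's differentiation theorem. We extend it to uniformly convex targets and deduce a uniform rectifiability theorem.

## 1. Introduction.

Let $(X,d)$ be a complete metric space, and let $\mu$ be a Borel measure which is positive and finite on balls. We ask at how many locations and scales a Lipschitz function on $X$ can fail to look affine. All balls below are closed. Recall that $X$ is a *PI space* if there are $C_\mu,C_P,\lambda,p\ge1$ such that every ball $B=B(x,r)$ satisfies $\mu(2B)\le C_\mu\mu(B)$ and
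$$\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le C_P\,r\Big(\frac1{\mu(\lambda B)}\int_{\lambda B}g^p\,d\mu\Big)^{1/p}\tag{1.1}$$
for every locally integrable $u$ and every upper gradient $g$ of $u$; see [HKST]. By Hölder's inequality we may, and do, assume that $p>\log_2C_\mu$.

Cheeger [Ch1] proved that Rademacher's theorem holds in PI spaces: at almost every point, a Lipschitz function is infinitesimally linear in finitely many Lipschitz coordinates which do not depend on the function. In $\mathbf R^n$ much more is true. By Dorronsoro's theorem [Do], the squared errors of affine approximation satisfy a Carleson condition. Estimates of this kind are known on uniformly rectifiable sets [DS, AMV], in Heisenberg groups [FO] and, in a weaker form, in Carnot groups [L]. Cheeger [Ch2] gave a general scheme for such estimates, and Hyde [H] proved a version in RCD spaces with harmonic functions as approximants.

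In the converse direction, Merlo [M] recently proved the WALA conjecture of David and Semmes: for Ahlfors regular measures in $\mathbf R^n$, weak approximation of Lipschitz functions by affine functions forces uniform rectifiability. Bate [Ba] treated a qualitative analogue in metric spaces.

For a general PI space the hypothesis concerns all scales, while Cheeger's conclusion is only infinitesimal. Hyde, Villa and Violo [HVV] point out this contrast. To our knowledge it has been open whether a finite-dimensional quantitative theorem holds in this generality. We prove that it does.

Fix $A,s$ such that, for $0<t\le r$, every ball of radius $r$ can be covered by $A(r/t)^s$ balls of radius $t$. Any $s$ above the Assouad dimension will do. Put $N:=\lfloor s\rfloor$. The numbers $C_\mu,C_P,\lambda,p,A,s$ are called the *data*.

Fix also a system $\mathcal D$ of dyadic cubes [HK]. The cubes of generation $j\in\mathbf Z$ form a Borel partition of $X$ which refines the preceding one. Such a cube $Q$ has size $\ell(Q)=2\rho^j$ and a center $z_Q$, and
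$$B(z_Q,a_0\ell(Q))\subset Q\subset B(z_Q,\ell(Q)).$$
Here $a_0>0$ and $\rho\le1/10$ are absolute constants. Cubes of different generations are regarded as different. The family $\mathcal D(R)$ consists of $R$ and its descendants. We put $B_Q:=B(z_Q,2\ell(Q))$ and, for a vector $c$, $|c|:=\sum|c_i|$.

The main theorem reads as follows.

**Theorem 1.1.** *Let $X$ be a PI space. There are $q,C,\sigma>0$, depending only on the data, and for each $Q\in\mathcal D$ a tuple $\varphi_Q$ of $k=k(Q)\le N$ real $1$-Lipschitz functions on $X$, with the following properties.*

*(i) $\operatorname{osc}(c\cdot\varphi_Q,B_Q)\ge\sigma|c|\,\ell(Q)$ for all $c\in\mathbf R^k$.*

*(ii) For a Lipschitz function $f$ put*
$$\Omega_f(Q):=\frac1{\ell(Q)}\inf_{c_0,\dots,c_k}\ \sup_{B_Q}\Big|f-c_0-\sum_{i=1}^kc_i\varphi_{Q,i}\Big|.\tag{1.2}$$
*Then for every $R\in\mathcal D$*
$$\sum_{Q\in\mathcal D(R)}\Omega_f(Q)^q\mu(Q)\le C\operatorname{Lip}(f)^q\mu(R).$$

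The coordinates $\varphi_Q$ depend neither on $f$ nor on the accuracy of approximation. The case $X=\mathbf R^n$ shows that $N$ cannot be lowered. Cheeger's charts cannot in general serve as $\varphi_Q$: on the grid of integer lines in the plane they are one-dimensional, whereas large balls require two coordinates. Our proof is effective and does not use Cheeger's theorem. It gives $q=(N+1)(N+2p+2)+1$. We do not know whether the Euclidean exponent $q=2$ can always be reached.

Cheeger and Kleiner [CK] extended Cheeger's theorem to targets with the Radon–Nikodým property. Uniform affine approximation, even on the line, requires a target with an equivalent uniformly convex norm [BJLPS]. This condition turns out to suffice on every PI space. For a map $F$ into a Banach space $Y$, define $\Omega_F(Q)$ by (1.2), with the same $\varphi_Q$ and with $c_i\in Y$.

**Theorem 1.2.** *Let $X$ be a PI space, $Y$ a uniformly convex Banach space, $F:X\to Y$ a $1$-Lipschitz map and $\varepsilon>0$. Then for every $R\in\mathcal D$*
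$$\sum\{\mu(Q):Q\in\mathcal D(R),\ \Omega_F(Q)>\varepsilon\}\le C\mu(R).$$
*Here $C$ depends only on $\varepsilon$, the data and the modulus of convexity of $Y$.*

If $X\subset Y$, put
$$b\beta(x,r):=\frac1r\inf_V\Big(\sup_{y\in B(x,r)}\operatorname{dist}(y,V)+\sup_{v\in V,\ \|v-x\|\le r}\operatorname{dist}(v,X)\Big),$$
where $V$ runs over the affine subspaces of dimension at most $N$.

**Theorem 1.3.** *Let a PI space $X$ be a subset of a uniformly convex Banach space $Y$, with the induced metric. Then for all $\varepsilon,r_0>0$ and $z\in X$*
$$\int_{B(z,r_0)}\int_0^{r_0}\chi_{\{b\beta>\varepsilon\}}(x,r)\,\frac{dr}r\,d\mu(x)\le C\mu(B(z,r_0)),\tag{1.3}$$
*with $C$ as in Theorem 1.2. If in addition $\mu$ is Ahlfors $s$-regular, then $s$ is an integer and $X$ is uniformly rectifiable.*

Azzam [A] proved the last assertion for $Y=\mathbf R^n$ and integer $s\ge2$, assuming (1.1) with exponent $s$. The Ahlfors regular Euclidean case is also close to the subject of [M]. Theorem 1.3 allows any Poincaré exponent and infinite-dimensional $Y$, and (1.3) needs no Ahlfors regularity.

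We now outline the method. Its first part resembles the proof of Shvartsman's self-improvement theorem for subhyperbolic domains [Sh]. There, a bound on the weighted length of a curve passes to its subarcs. As a result, each arc contains a fixed portion on which the weight is constant up to a factor. Removing such portions repeatedly leaves a Cantor-type remainder of geometrically small size, on which a crude estimate is enough. We apply weighted lengths and a similar iteration to the oscillation of a Lipschitz function across scales.

Put
$$\|f\|_Q:=\frac{\operatorname{osc}(f,B_Q)}{4\ell(Q)},\qquad \operatorname{sl}(f;x,t):=\frac1t\Big(\max_{B(x,t)}f-f(x)\Big).$$
Both quantities are at most $\operatorname{Lip}(f)$. A nonempty family $S\subset\mathcal D(Q_0)$ is a *tree* with $\operatorname{top}S=Q_0$ if, together with any cube, it contains all the ancestors of that cube in $\mathcal D(Q_0)$. A nonempty intersection of two trees is a tree. A cube $P$ is an *$m$-neighbor* of $Q$ if
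$$P\cap B_Q\ne\emptyset\quad\text{and}\quad\rho^m\ell(Q)\le\ell(P)\le\ell(Q)/\rho.$$
We write $S^{(m)}$ for the family of $m$-neighbors of members of $S$.

**Theorem 1.4.** *There is $K_0\ge1$, depending only on the data, with the following property. Let $h=(h_1,\dots,h_n)$ be $1$-Lipschitz functions, $m\ge1$, $0<\delta\le1$ and $R\in\mathcal D$. Then $\mathcal D(R)$ can be partitioned into a family $\mathcal B$ and trees $S\in\mathcal S$ so that*
$$\sum_{Q\in\mathcal B}\mu(Q)+\sum_{S\in\mathcal S}\mu(\operatorname{top}S)\le C(n,m)\,\delta^{-n-2p-1}\mu(R).\tag{1.4}$$
*Moreover, for $S\in\mathcal S$, $P,P'\in S^{(m)}$, $x\in P'$ and $c\in\mathbf R^n$,*
$$\|c\cdot h\|_P\le K_0\big(\|c\cdot h\|_{P'}+\delta|c|\big),\tag{1.5}$$
$$\|c\cdot h\|_P\le K_0\big(\operatorname{sl}(c\cdot h;x,\ell(P'))+\delta|c|\big).\tag{1.6}$$

This is a multiscale form of Keith's Lip–lip inequality [K]. We prove it in Section 2. In Section 3 we show that a system of coordinates which fails to approximate some function can be enlarged, and that $N+1$ coordinates can survive on few cubes only. In Section 4 we choose the enlargements independently of the function and prove Theorem 1.1. Section 5 contains the proofs of Theorems 1.2 and 1.3.

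## 2. Lipschitz functions on PI spaces: weighted lengths and self-improvement.

The letter $C$ stands for constants which depend on the data and on any parameters shown. Its value may vary from line to line.

A PI space is proper and quasiconvex [HKST]. For $y\in Q$ we have
$$B(y,\ell(Q))\subset B_Q\subset B(y,3\ell(Q)),\qquad\operatorname{sl}(f;y,\ell(Q))\le4\|f\|_Q.\tag{2.1}$$
Since $4\rho\le1$, it follows that
$$B_Q\subset B_P\quad\text{whenever } P\cap B_Q\ne\emptyset\text{ and }\ell(P)=\ell(Q)/\rho.\tag{2.2}$$

Put $\Lambda:=2\lambda$. Because $p>\log_2C_\mu$, summing (1.1) over the balls $B(y,2^{-i}r)$, $y\in B=B(x,r)$, gives Morrey's inequality
$$\operatorname{osc}(u,B)\le C_0\,r\Big(\frac1{\mu(\Lambda B)}\int_{\Lambda B}g^p\,d\mu\Big)^{1/p}\tag{2.3}$$
for continuous $u$ with upper gradient $g$. We take $C_0\ge1$ and put $C_1:=3C_0$.

The first lemma says that oscillation persists at all smaller scales on a definite part of a ball. Regularization by a weighted length is also a basic tool in [Ch1].

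**Lemma 2.1.** *Let $f$ be $1$-Lipschitz, $B=B(x,r)$ and $\operatorname{osc}(f,B)\ge\tau r>0$. Then the set*
$$G:=\{y\in\Lambda B:\ \operatorname{sl}(f;y,t)\ge\tau/C_1\text{ for all }0<t\le r\}$$
*satisfies $\mu(G)\ge(\tau/C_1)^p\mu(\Lambda B)$.*

*Proof.* Put $\theta:=\tau/C_1$. Let $U$ be the set of $y\in X$ with $\operatorname{sl}(f;y,t)<\theta$ for some $t\le r$. This set is open, since at a nearby point $y'$ one can use the radius $t-d(y,y')$. Put $g:=\theta+\chi_{X\setminus U}$. We claim that every curve $\gamma:[0,l]\to X$ parameterized by arclength satisfies
$$f(\gamma(l))-f(\gamma(0))\le\int_\gamma g\,ds+\theta r.\tag{2.4}$$

Let $O\subset\mathbf R$ be an open set containing $\gamma^{-1}(X\setminus U)$. Let $a$ be the largest number in $[0,l]$ such that
$$f(\gamma(a))-f(\gamma(0))\le\theta a+|O\cap[0,a]|.$$
Suppose $a<l$. Since $f\circ\gamma$ is $1$-Lipschitz, maximality gives $a\notin O$. Hence $\operatorname{sl}(f;\gamma(a),t)<\theta$ for some $t\le r$. If $a+t\le l$, we could replace $a$ by $a+t$. Thus $l-a<t$, and so $f(\gamma(l))-f(\gamma(a))\le\theta r$. In either case the left side of (2.4) is at most $\theta l+|O|+\theta r$. Shrinking $O$ proves (2.4).

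Define
$$u(y):=\inf_\gamma\Big\{f(\gamma(0))+\int_\gamma g\,ds\Big\},$$
where $\gamma$ runs over the rectifiable curves ending at $y$, the constant curve included. By (2.4), $f-\theta r\le u\le f$. Concatenation of curves shows that $g$ is an upper gradient of $u$, and $u$ is Lipschitz by quasiconvexity. As $G=\Lambda B\setminus U$, inequality (2.3) yields
$$3C_0\theta=\tau\le\theta+C_0\theta+C_0\big(\mu(G)/\mu(\Lambda B)\big)^{1/p}.\qquad\Box$$

Put $K:=\max\{2\Lambda,4C_1\}$. Let $P$ be a proper descendant of $Q$. We call $(Q,P)$ a *$\tau$-jump* of $f$ in each of the following two cases:

(a) one of $\|f\|_Q,\|f\|_P$ is greater than $K\tau$ and the other is less than $\tau/K$;

(b) $\|f\|_Q>K\tau$, and $\operatorname{sl}(f;y,\ell(Q)/2)<\tau/K$ for all $y\in P$.

Pairs $(Q_1,P_1),(Q_2,P_2),\dots$ are *consecutive* if $Q_{i+1}\in\mathcal D(P_i)$ for every $i$. For $x\in R$, let $J_R(x)$ be the supremum of the number of consecutive $\tau$-jumps formed by cubes of $\mathcal D(R)$ containing $x$.

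**Lemma 2.2.** *If $f$ is $1$-Lipschitz and $0<\tau\le1$, then $\int_RJ_R\,d\mu\le C\tau^{-p}\mu(R)$.*

*Proof.* We first find a set $G\subset R$ with $\mu(G)\ge C^{-1}\tau^p\mu(R)$ on which $J_R\le j_0$, where $j_0$ depends only on the data.

Put $r_0:=a_0\ell(R)/(2\Lambda)$ and $B_0:=B(z_R,r_0)$. For $x\in B_0$, let $r(x)$ be the largest $r\in\{2^{-i}r_0:i\ge0\}$ with $\operatorname{osc}(f,B(x,r))\ge\tau r$. Let $G_x\subset B(x,\Lambda r(x))\subset R$ be the corresponding set from Lemma 2.1. If there is no such $r$, put $r(x):=0$ and $G_x:=\{x\}$. Denote the set of these exceptional points by $H$.

By the $5r$-covering lemma, there are disjoint balls $B(x_i,\Lambda r(x_i))$ whose fivefold dilates cover $B_0\setminus H$. Put $G:=H\cup\bigcup_iG_{x_i}$. Then
$$\mu(G)\ge\max\{\mu(H),\,C^{-1}\tau^p\mu(B_0\setminus H)\}\ge C^{-1}\tau^p\mu(R).$$

Let $y\in G_x$, and let $Q\ni y$ satisfy $\ell(Q)\le r_0/(4\Lambda)$. This restriction excludes boundedly many generations of $\mathcal D(R)$.

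If $\ell(Q)>r(x)$, then $B_Q\subset B(x,4\Lambda\ell(Q))$, and the maximality of $r(x)$ gives $\|f\|_Q\le2\Lambda\tau\le K\tau$.

If $\ell(Q)\le r(x)$, then $\operatorname{sl}(f;y,\ell(Q)/2)\ge\tau/K$ and, by (2.1), $\|f\|_Q\ge\tau/K$.

Therefore these cubes form no jump of type (b), and a jump of type (a) must go from the first range of sizes to the second. This proves that $J_R\le j_0$ on $G$.

Now consider the maximal cubes $P$ at which a sequence of $j_0+1$ consecutive jumps in $\mathcal D(R)$ ends. They miss $G$, so their total measure is at most $(1-C^{-1}\tau^p)\mu(R)$. On each of them $J_R\le j_0+1+J_P$, and outside them $J_R\le j_0$. Repeating the construction in each $P$, we get
$$\mu\{J_R\ge i(j_0+1)\}\le(1-C^{-1}\tau^p)^i\mu(R),\qquad i=1,2,\dots$$
Summation over $i$ finishes the proof. $\Box$

The last step is the iteration mentioned in the introduction, in the John–Nirenberg form familiar from [DS].

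*Proof of Theorem 1.4.* Choose a $\delta$-net $Z$ in the sphere $\{|c|=1\}$ with at most $(3/\delta)^n$ points. Call a pair of cubes a *break* if it is a $\tau$-jump of $c'\cdot h$ for some $c'\in Z$ and some $\tau=2^{-i}\in[\delta,1]$. Define $J^*_{R'}$ like $J_{R'}$, with breaks in place of jumps. By Lemma 2.2,
$$\int_{R'}J^*_{R'}\,d\mu\le C(n)\delta^{-n-p}\mu(R'),\qquad R'\in\mathcal D.\tag{2.5}$$

Put $K_1:=6K^2+2$ and $\nu_Q(c):=\|c\cdot h\|_Q+\delta|c|$. Write $Q\sim P$ if $K_1^{-1}\nu_Q\le\nu_P\le K_1\nu_Q$. We need two sources of breaks.

First, nested cubes with $Q\not\sim P$ form a break. Indeed, let $|c|=1$ and, say, $\nu_Q(c)>K_1b$, where $b:=\nu_P(c)\ge\delta$. Take $c'\in Z$ with $|c-c'|\le\delta$. Then $\|c'\cdot h\|_P\le b$ and $1\ge\|c'\cdot h\|_Q>6K^2b$. So (a) holds for the dyadic number $\tau\in(3Kb,6Kb]$, which lies in $[\delta,1]$.

Second, call $P$ a *peak* if, for some $x\in P$ and some $c$ with $|c|=1$,
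$$\|c\cdot h\|_P>K_1b,\qquad\text{where } b:=\operatorname{sl}(c\cdot h;x,\ell(P))+\delta.$$
Let $i_0$ be the least integer with $\rho^{i_0}\le\delta/4$. Let $P^-\ni x$ be the cube $i_0$ generations below $P$. With $c'$ as before, $\|c'\cdot h\|_P>6K^2b$. Every $y\in P^-$ satisfies $d(x,y)\le\delta\ell(P)/2$, whence $\operatorname{sl}(c'\cdot h;y,\ell(P)/2)\le3b$. Thus $(P,P^-)$ satisfies (b) with the same choice of $\tau$.

Call a cube *unsteady* if it is a peak, or if it is not in the relation $\sim$ with at least one of its first $m+1$ ancestors. We split the generations into residue classes, modulo $i_0$ for the first kind and modulo $m+1$ for the second. Within a class, the associated breaks containing a given point are consecutive. We also have $i_0\le C/\delta$ and, by doubling, $\mu(P)\le C\delta^{-p}\mu(P^-)$. Estimating the first $m+1$ generations trivially, we obtain from (2.5)
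$$\sum\{\mu(P):P\in\mathcal D(R')\text{ unsteady}\}\le C(n,m)\delta^{-n-2p-1}\mu(R').\tag{2.6}$$

Let $\mathcal B$ consist of the cubes $Q\in\mathcal D(R)$ which have an unsteady $m$-neighbor. A cube is an $m$-neighbor of at most $C(m)$ cubes, all of comparable measure. All the neighbors in question belong to the families $\mathcal D(R')$ of the boundedly many cubes $R'$ of size $\ell(R)/\rho$ meeting $B_R$. Hence (2.6) gives the bound for $\mathcal B$ in (1.4).

Let $Q\in\mathcal D(R)\setminus\mathcal B$, and let $P$ be an $m$-neighbor of $Q$. Let $\hat P\supset P$ be the cube of size $\ell(Q)/\rho$, and let $\hat Q$ be the grandparent of $Q$. Applying (2.2) twice, we get $B_Q\subset B_{\hat P}\subset B_{\hat Q}$. Therefore $\rho\nu_Q\le\nu_{\hat P}\le\rho^{-1}\nu_{\hat Q}$. Since $P\sim\hat P$ and $Q\sim\hat Q$, the norms $\nu_P$ and $\nu_Q$ agree up to the factor $K_1^2/\rho$.

We partition $\mathcal D(R)\setminus\mathcal B$ into trees from the top down. Take a largest cube $Q_0$ not yet used. Its tree consists of all $Q\in\mathcal D(Q_0)$ such that every cube $Q'$ from $Q$ to $Q_0$ satisfies $Q'\notin\mathcal B$ and $Q'\sim Q_0$.

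Each top is either $R$, or a child of a cube of $\mathcal B$, or forms a break with the top of the tree containing its parent. Breaks of the last kind which contain a given point are consecutive. So (2.5) completes the proof of (1.4).

Finally, any two norms $\nu_P$, $P\in S^{(m)}$, agree up to the factor $(K_1^3/\rho)^2$, and $S^{(m)}$ contains no peaks. This gives (1.5) and (1.6) with $K_0:=(K_1+1)(K_1^3/\rho)^2$. $\Box$

## 3. Charts on dyadic cubes.

Put
$$L:=8K_0/\rho,\qquad\kappa:=(4K_0L)^{-1},\qquad\sigma:=(1+1/\kappa)^{-N-1},\qquad\alpha:=N+2p+2.$$
For a tuple $\psi$ of functions, let $\operatorname{dist}_Q(f,\psi):=\min_c\|f-c\cdot\psi\|_Q$.

**Definition 3.1.** A tuple $\psi=(\psi_1,\dots,\psi_k)$ of $1$-Lipschitz functions on $X$ is a *chart on $Q$* if
$$\operatorname{dist}_Q\big(\psi_i,(\psi_1,\dots,\psi_{i-1})\big)\ge\kappa,\qquad i=1,\dots,k.$$
The empty tuple is a chart on every cube.

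For a chart we have $|c_k|\le\|c\cdot\psi\|_Q/\kappa$. Induction on $k$ then gives
$$\|c\cdot\psi\|_Q\ge\sigma|c|\qquad\text{if }k\le N+1.\tag{3.1}$$

The point of the next lemma is that $\kappa$ does not depend on $\varepsilon$.

**Lemma 3.2.** *Let $\psi$ be a tuple of $k\le N$ $1$-Lipschitz functions. Let $f$ be $1$-Lipschitz, $0<\varepsilon\le1$ and $R\in\mathcal D$. Then the family*
$$\mathcal F:=\{Q\in\mathcal D(R):\ \psi\text{ is a chart on }Q,\ \operatorname{dist}_Q(f,\psi)>\varepsilon\}$$
*is covered by a family $\mathcal B$ and trees $S\subset\mathcal D(R)$ such that*
$$\sum_{Q\in\mathcal B}\mu(Q)+\sum_S\mu(\operatorname{top}S)\le C\varepsilon^{-\alpha}\mu(R).\tag{3.2}$$
*For each of these trees there is a $1$-Lipschitz function $g$ with $\operatorname{dist}_Q(g,\psi)\ge\kappa$ for all $Q\in S$.*

*Proof.* Fix $m$ with $L\rho^m\le1/(4K_0)$. Apply Theorem 1.4 to $h=(\psi,f)$ with $\delta:=\sigma\varepsilon/(6K_0)$, and discard the trees which miss $\mathcal F$. This gives (3.2).

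Let $S$ be a remaining tree, $Q_0$ its top, and $Q^*\in S\cap\mathcal F$. If $v=c\cdot\psi+bf$, then $\varepsilon|b|\le\|v\|_{Q^*}$ and $\sigma|c|\le\|v\|_{Q^*}+|b|$. Hence $\delta(|c|+|b|)\le\|v\|_{Q^*}/(2K_0)$, and (1.5) gives
$$(2K_0)^{-1}\|v\|_{Q^*}\le\|v\|_P\le2K_0\|v\|_{Q^*},\qquad P\in S^{(m)}.$$
Choose $v$ of this form with $\|v\|_{Q^*}=\operatorname{dist}_{Q^*}(v,\psi)=1$. Then
$$\|v\|_P\le2K_0,\qquad\operatorname{dist}_P(v,\psi)\ge(2K_0)^{-1},\qquad P\in S^{(m)}.\tag{3.3}$$

The Lipschitz constant of $v$ may be large, so we modify $v$. Let $P\in S^{(m)}$. All ancestors of $P$ of size at most $\ell(Q_0)/\rho$ belong to $S^{(m)}$. By (2.2), the cube $\hat P\supset P$ of exactly this size satisfies $B_{\hat P}\supset B_{Q_0}$.

Given $y\in B_{Q_0}$, let $P'$ be the smallest cube in the chain from $P$ to $\hat P$ with $y\in B_{P'}$. By (2.1), either $P'=P$ or $\rho\,\ell(P')<d(y,z_P)$. So (3.3) implies
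$$|v(y)-v(z_P)|\le L\big(d(y,z_P)+\ell(P)\big),\qquad y\in B_{Q_0}.\tag{3.4}$$
Define
$$w(y):=\inf_{P\in S^{(m)}}\big\{v(z_P)+L\big(d(y,z_P)+\ell(P)\big)\big\}.$$
By (3.4), $w\ge v$ on $B_{Q_0}$. In particular $w$ is finite and $L$-Lipschitz on $X$.

Let $Q\in S$ and $y\in B_Q$. Using the cube $P\ni y$ of size $\rho^m\ell(Q)$, we find $w(y)\le v(y)+4L\rho^m\ell(Q)$. Thus $\|w-v\|_Q\le1/(4K_0)$. By (3.3), the function $g:=w/L$ has the required property. $\Box$

We next bound the length of a chart. The argument is a finite-scale version of the fact that blow-ups of Cheeger's charts are Lipschitz quotient maps, due to Schioppa [Sc] and G. C. David [Da]. Below $|\cdot|_2$ is the Euclidean norm.

**Lemma 3.3.** *Let $h=(h_1,\dots,h_n)$ be $1$-Lipschitz functions on a proper metric space, and let $0<\omega\le1$, $t>0$. Suppose that*
$$\operatorname{sl}(c\cdot h;x,t)\ge\omega|c|\qquad\text{for all }c\in\mathbf R^n,\ x\in B(x_0,r).$$
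*Then every $v\in\mathbf R^n$ with $|v-h(x_0)|_2\le\omega r/2$ lies within distance $nt/\omega$ of $h(B(x_0,r))$.*

*Proof.* Suppose that $x_i\in B(x_0,r)$ has been chosen and that $D_i:=|v-h(x_i)|_2>nt/\omega$. Put $c:=(v-h(x_i))/D_i$. There is $x_{i+1}\in B(x_i,t)$ with $c\cdot(h(x_{i+1})-h(x_i))\ge\omega t$. Then
$$D_{i+1}^2\le D_i^2-2D_i\omega t+nt^2\le(D_i-\omega t/2)^2.$$
Consequently $0\le D_{i+1}\le D_0-(i+1)\omega t/2$, and so $(i+1)t\le r$. Thus the points stay in $B(x_0,r)$, and the process terminates. $\Box$

**Lemma 3.4.** *For every tuple $h$ of length $N+1$ and every $R\in\mathcal D$,*
$$\sum\{\mu(Q):Q\in\mathcal D(R),\ h\text{ is a chart on }Q\}\le C\mu(R).$$

*Proof.* Apply Theorem 1.4 with $\delta=\omega:=\sigma/(2K_0)$ and a large $m$. It suffices to show that every cube in the sum belongs to $\mathcal B$.

Suppose that such a cube $Q$ lies in a tree. By (3.1) and (1.6), the hypothesis of Lemma 3.3 holds on $B_Q$ with $t=\rho^m\ell(Q)$. The ball $B_Q$ is covered by $A(2\rho^{-m})^s$ balls of radius $t$. Hence a ball of radius $\omega\ell(Q)$ in $\mathbf R^{N+1}$ is covered by the same number of balls of radius $Ct$. Comparing volumes, we get $1\le C\rho^{m(N+1-s)}$, with $C$ independent of $m$. Since $s<N+1$, this fails for some $m$ depending only on the data. $\Box$

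## 4. Approximation of Lipschitz functions by charts.

The trees in Lemma 3.2 depend on $f$. We need one partition which cuts none of them too often. It will be random. At each step we use the optimal strategy of a symmetric game, known in voting theory as a maximal lottery [F].

**Lemma 4.1.** *Let $\mathcal E$ be a finite collection of finite trees, and suppose that every tree contained in a member of $\mathcal E$ belongs to $\mathcal E$. Then there is a random partition $\mathcal P$ of the family of cubes $\bigcup\mathcal E$ into members of $\mathcal E$ such that, for every $S\in\mathcal E$,*
$$\mathbb E\sum_{S'\in\mathcal P,\ S\cap S'\ne\emptyset}\mu(\operatorname{top}(S\cap S'))\le3\mu(\operatorname{top}S).\tag{4.1}$$

*Proof.* For $S,S'\in\mathcal E$ with a common top $Q$, let $W(S,S')$ be the measure of the union of the cubes of $S\setminus S'$. A cube of $S\setminus S'$ cannot meet a cube of $S'\setminus S$, since the larger of the two would belong to both trees. Hence
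$$W(S,S')+W(S',S)\le\mu(Q).$$
So $W$ has mean at most $\mu(Q)/2$ whenever its arguments are independent and equally distributed. By von Neumann's minimax theorem, there is a probability $\pi_Q$ on the members of $\mathcal E$ with top $Q$ such that
$$\sum_{S'}\pi_Q(S')W(S,S')\le\mu(Q)/2\quad\text{for every }S\in\mathcal E\text{ with top }Q.\tag{4.2}$$

Go through the cubes of $\bigcup\mathcal E$ in order of decreasing size. Whenever a cube $Q$ is not yet in a chosen tree, choose a tree with law $\pi_Q$, independently of the past. The chosen trees form a partition $\mathcal P$.

Fix $S\in\mathcal E$. Give rank $0$ to the piece $S\cap S'$ containing $\operatorname{top}S$. Give rank $j+1$ to a piece if the parent of its top lies in a piece of rank $j$. Let $M_j$ be the total measure of the tops of rank $j$. Then $M_1\le M_0=\mu(\operatorname{top}S)$.

If $S\cap S'$ has rank $j\ge1$ and top $Q$, then $Q=\operatorname{top}S'$. The tops of rank $j+1$ below $Q$ have total measure $W(S\cap\mathcal D(Q),S')$. The event that $Q$ is a top of rank $j$ depends only on earlier choices. Thus (4.2) gives $\mathbb EM_{j+1}\le\frac12\mathbb EM_j$ for $j\ge1$, and (4.1) follows. $\Box$

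**Proposition 4.2.** *Let $T$ be a finite tree, and let $\psi$ be a chart of length $k\le N$ on every cube of $T$. Then, on a finite probability space, there are random charts $\phi_Q$ on the cubes $Q\in T$, of length at most $N$ and beginning with $\psi$, such that*
$$\sum_{Q\in T\cap\mathcal D(R)}\mathbb P\{\operatorname{dist}_Q(f,\phi_Q)>\varepsilon\}\,\mu(Q)\le C\varepsilon^{-(N+1-k)\alpha}\mu(R)\tag{4.3}$$
*for all $R\in T$, all $1$-Lipschitz $f$ and all $0<\varepsilon\le1$.*

*Proof.* Since $\phi_Q$ will begin with $\psi$, only cubes of the family $\mathcal F$ of Lemma 3.2 can contribute to (4.3). By (3.2), it is enough to bound the contribution of each tree $S$ of that lemma by
$$C\varepsilon^{-(N-k)\alpha}\mu(\operatorname{top}S).\tag{4.4}$$
We use downward induction on $k$. For $k=N$, put $\phi_Q:=\psi$. A single tuple $(\psi,g)$ of length $N+1$ is a chart on all cubes of $S\cap T$, so Lemma 3.4 gives (4.4).

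Let $k<N$. Let $\mathcal E$ consist of all trees $S'\subset T$ for which some tuple $(\psi,g_{S'})$ is a chart on every cube of $S'$. Fix one such $g_{S'}$ for each of them. Take the random partition $\mathcal P$ of Lemma 4.1. On each $S'\in\mathcal P$, use the random charts which the induction hypothesis provides for $S'$ and $(\psi,g_{S'})$. On the remaining cubes put $\phi_Q:=\psi$. This construction does not involve $f$, $\varepsilon$ or $R$.

For a tree $S$ of Lemma 3.2, the family $S\cap T$ is empty or belongs to $\mathcal E$. Conditionally on $\mathcal P$, a nonempty piece $S\cap S'$ contributes at most $C\varepsilon^{-(N-k)\alpha}\mu(\operatorname{top}(S\cap S'))$. Now (4.1) gives (4.4). $\Box$

Randomness can be removed on each cube separately. We use the greedy selection known from the theory of reduced bases [BMPPT].

**Lemma 4.3.** *Let $E$ be a random subspace of dimension at most $N$ in a seminormed space, taking finitely many values. Then one of its values, $E^*$, satisfies*
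$$\operatorname{dist}(f,E^*)\le C(N)\,\mathbb E\operatorname{dist}(f,E)\qquad\text{for all }f.$$

*Proof.* Put $H_M:=\{f:\|f\|\le M,\ \mathbb E\operatorname{dist}(f,E)\le1\}$. It suffices to find, for each $M$, a value of $E$ within distance $C(N)$ of every point of $H_M$. Indeed, one value then works for arbitrarily large $M$, and the claim follows by homogeneity.

Put $V_j:=\operatorname{span}(v_1,\dots,v_j)$ and $D_j:=\sup_{f\in H_M}\operatorname{dist}(f,V_j)$, where $v_{j+1}\in H_M$ is chosen so that $\operatorname{dist}(v_{j+1},V_j)\ge D_j/2$. Suppose that $D_{k-1}>0$, $f\in H_M$ and $u=c_0f+\sum_{i=1}^kc_iv_i$. Taking distances to $V_{j-1}$, we find
$$|c_j|\le2\Big(\frac{\|u\|}{D_{k-1}}+|c_0|+\sum_{i>j}|c_i|\Big),\qquad1\le j\le k.$$
Hence
$$\sum_{j=1}^k|c_j|\le3^k\Big(\frac{\|u\|}{D_{k-1}}+|c_0|\Big).\tag{4.5}$$

Some value of $E$ satisfies $\sum_{i\le N+1}\operatorname{dist}(v_i,E)\le N+1$. The nearest points to $v_1,\dots,v_{N+1}$ in this subspace are linearly dependent. So there are $c_i$ with $\max|c_i|=1$ and $\|\sum c_iv_i\|\le N+1$. By (4.5) with $c_0=0$, we get $D_N\le C':=(N+1)3^{N+1}$.

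Let $k\le N$ be the first index with $D_k\le C'$. If $k=0$, any value of $E$ will do. Otherwise each $f\in H_M$ can be written as $u+\sum_{i\le k}c_iv_i$ with $\|u\|\le C'<D_{k-1}$, and (4.5) gives $\sum|c_i|\le2\cdot3^N$. Choose a value $E^*$ with $\sum_{i\le k}\operatorname{dist}(v_i,E^*)\le N$. Then $\operatorname{dist}(f,E^*)\le C'+2N3^N$. $\Box$

*Proof of Theorem 1.1.* Put $q:=(N+1)\alpha+1$ and fix $j\ge1$. The cubes of generations $-j,\dots,j$ split into finite trees whose tops are the cubes of generation $-j$. Apply Proposition 4.2 to each such tree $T$ with the empty chart. Multiplying (4.3) by $q\varepsilon^{q-1}$ and integrating over $(0,1)$, we obtain
$$\sum_{Q\in T\cap\mathcal D(R)}\mathbb E\big[\operatorname{dist}_Q(f,\phi_Q)^q\big]\mu(Q)\le C\mu(R)$$
for all $1$-Lipschitz $f$ and all $R\in T$. By Lemma 4.3 and Jensen's inequality, there are deterministic charts $\varphi^j_Q$ of length at most $N$, independent of $f$, with
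$$\sum_{Q\in T\cap\mathcal D(R)}\operatorname{dist}_Q(f,\varphi_Q^j)^q\mu(Q)\le C\mu(R).$$

Normalize these charts to vanish at $z_Q$. By the Arzelà–Ascoli theorem and a diagonal argument, there is a subsequence along which, for every $Q$, the length of $\varphi_Q^j$ stabilizes and $\varphi^j_Q\to\varphi_Q$ locally uniformly. Inequality (3.1) passes to the limit and gives (i). It also bounds the minimizing coefficients by $2/\sigma$, so that
$$\operatorname{dist}_Q(f,\varphi^j_Q)\to\operatorname{dist}_Q(f,\varphi_Q)=\tfrac12\Omega_f(Q).$$
Fatou's lemma gives (ii). $\Box$

## 5. Lipschitz mappings into uniformly convex spaces.

In this section constants may also depend on the modulus of convexity $\delta_Y$ of $Y$. We denote the unit ball of $Y^*$ by $B^*$, and write $\xi F$ for $\xi\circ F$. The next result reduces a vector-valued map to a controlled family of scalar functions. Its proof uses James's separation criterion for superreflexivity [J].

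**Proposition 5.1.** *Let $F:X\to Y$ be $1$-Lipschitz, $0<\eta<1$ and $R\in\mathcal D$. There are a family $\mathcal B\subset\mathcal D(R)$ and pairs $(R_a,\xi_a)\in\mathcal D(R)\times B^*$ such that*
$$\sum_{Q\in\mathcal B}\mu(Q)+\sum_a\mu(R_a)\le C(\eta)\mu(R)$$
*and the following holds. For each $Q\in\mathcal D(R)\setminus\mathcal B$ and each $\xi\in B^*$, there is an index $a$ with $Q\in\mathcal D(R_a)$ and $\|(\xi-\xi_a)F\|_Q\le2\eta$.*

*Proof.* Put $\theta:=\eta/(12C_1)$. We define stopping cubes, starting with $R_0=R$ at level $0$. Let $R_j$ be a cube of level $j$, with predecessors $R_0,\dots,R_{j-1}$. Its successors are the maximal cubes $P\in\mathcal D(R_j)$ such that $\Lambda B_P\subset R_j$ and, for some $\xi_P\in B^*$,
$$\|\xi_PF\|_P>\eta,\qquad\max_{i\le j}\|\xi_PF\|_{R_i}\le\theta.\tag{5.1}$$
We claim that, for some $M=M(\eta)$, the cubes of level $M$ cover at most half of the measure of $R$.

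Suppose that they cover more. For each stopping cube $P\ne R$, Lemma 2.1 gives a set $G_P\subset\Lambda B_P$ with $\mu(G_P)\ge C^{-1}\eta^p\mu(\Lambda B_P)$. By (2.1),
$$\|\xi_PF\|_Q\ge3\theta\quad\text{if }Q\cap G_P\ne\emptyset\text{ and }\ell(Q)\le2\ell(P).\tag{5.2}$$
By the $5r$-covering lemma, the sets $G_P$ of any one level $j\in\{1,\dots,M\}$ cover a subset of $R$ of measure at least $C^{-1}\eta^p\mu(R)$. So some point $y$ belongs to a set $G_{P_j}$ of level $j$ for at least $C^{-1}\eta^pM$ values of $j$. Let $I$ be the set of these values, without the largest one, and put $\xi_j:=\xi_{P_j}$.

Let $R_i$ now denote the cube of level $i$ containing $y$. Since $G_{P_j}$ lies in the immediate predecessor of $P_j$, the predecessors of $P_j$ are $R_0,\dots,R_{j-1}$. In particular $R_i$ exists for all $i\in I$.

If $i>j$ are in $I$, then $\ell(R_i)\le2\ell(P_j)$. This is clear when $P_j=R_j$. Otherwise $z_{P_j}\notin R_j$, while $B(y,\Lambda\ell(R_i))\subset\Lambda B_{R_i}\subset R_j$. Hence $\Lambda\ell(R_i)<d(y,z_{P_j})\le2\Lambda\ell(P_j)$. By (5.1) and (5.2), for $i,j\in I$ we therefore have
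$$\|\xi_jF\|_{R_i}\le\theta\quad(i<j),\qquad\|\xi_jF\|_{R_i}\ge3\theta\quad(i>j).$$

In each $B_{R_i}$ choose a $2\theta\ell(R_i)$-dense list of points $x_{i,1},\dots,x_{i,n}$, with $n=n(\eta)$. For $e=(e_1,e_2)$ put
$$v_{i,e}:=\frac{F(x_{i,e_1})-F(x_{i,e_2})}{4\ell(R_i)}.$$
These vectors lie in the unit ball of $Y$. If $i<j$, then $\xi_j(v_{i,e})\le\theta$ for all $e$. If $i>j$, then $\xi_j(v_{i,e})\ge2\theta$ for some $e=e(i,j)$.

Fix an integer $l$. If $M$ is large, Ramsey's theorem gives $2^{l+1}$ indices in $I$ on which $e(i,j)$ is constant. Taking every second index, we obtain vectors $w_1,\dots,w_{2^l}$ in the unit ball such that
$$\operatorname{dist}\big(\operatorname{conv}\{w_i:i\le k\},\operatorname{conv}\{w_i:i>k\}\big)\ge\theta,\qquad1\le k<2^l.$$
Let $b_i$ be the largest norm of an average of these vectors over a dyadic block of length $2^i$. Averages over adjacent blocks are at least $\theta$ apart. So, for $i<l$, we have $b_i\ge\theta/2$ and $b_{i+1}\le(1-\delta_Y(\theta))b_i$. This is impossible for large $l$, and the claim is proved.

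Restart the construction in each cube of level $M$, treating it as a new cube of level $0$, and continue in this way. The family $\mathcal R$ of all stopping cubes satisfies $\sum_{R'\in\mathcal R}\mu(R')\le2M\mu(R)$.

Let $R'=R_j\in\mathcal R$ have level $j<M$. By sampling $F$ on fine nets of $B_{R_0},\dots,B_{R_j}$, we find a set $\Xi(R')\subset B^*$ of at most $C(\eta)$ elements which is $2\theta$-dense in $B^*$ for the seminorm $\max_{i\le j}\|\xi F\|_{R_i}$. The required pairs are all $(R',\xi')$ with $R'\in\mathcal R$ and $\xi'\in\Xi(R')$.

Given $Q\in\mathcal D(R)$, let $R'\in\mathcal R$ be the smallest cube with $Q\in\mathcal D(R')$. Put $Q$ in $\mathcal B$ if $\Lambda B_Q\not\subset R'$. Otherwise no functional in $B^*$ satisfies (5.1) for $P=Q$. Applying this to $(\xi-\xi')/2$, with $\xi'\in\Xi(R')$ nearest to $\xi$, we get $\|(\xi-\xi')F\|_Q\le2\eta$.

It remains to estimate $\mathcal B$. Let $Q^\circ\ni z_Q$ be the descendant of $Q$ lying $j_1$ generations below it, where the constant $j_1$ is so large that $\Lambda B_{Q^\circ}\subset Q$. If $Q\in\mathcal D(R')$, then $\Lambda B_P\subset R'$ for every $P\in\mathcal D(Q^\circ)$. So the sets $Q^\circ$, for the cubes $Q\in\mathcal B$ assigned to $R'$, overlap at most $j_1$ times. Since $\mu(Q)\le C\mu(Q^\circ)$, these cubes contribute at most $C\mu(R')$. $\Box$

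*Proof of Theorem 1.2.* Let $\mathcal A$ be the space of functions on $B_Q$ spanned by $1$ and $\varphi_Q$. Choose $x_0,\dots,x_k\in B_Q$ maximizing the absolute value of the evaluation determinant of a basis of $\mathcal A$. The corresponding Lagrange basis $e_0,\dots,e_k$ satisfies $|e_i|\le1$. Thus $f\mapsto\sum f(x_i)e_i$ is a projection onto $\mathcal A$ of norm at most $N+1$. Applying the same formula to $F$, we obtain
$$\Omega_F(Q)\le(N+2)\sup_{\xi\in B^*}\Omega_{\xi F}(Q).$$

Use Proposition 5.1 with $\eta:=\varepsilon/(5N+10)$; we may assume $\varepsilon\le1$. If $Q\notin\mathcal B$ and $\Omega_F(Q)>\varepsilon$, then $Q\in\mathcal D(R_a)$ and $\Omega_{\xi_aF}(Q)>\eta$ for some $a$. By Theorem 1.1, the measures of such cubes sum to at most $C\eta^{-q}\sum_a\mu(R_a)\le C(\varepsilon)\mu(R)$. $\Box$

*Proof of Theorem 1.3.* Let $F$ be the inclusion of $X$ in $Y$. Call $Q$ *$m$-good* if $\Omega_F(Q)<\rho^m$ and
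$$\operatorname{sl}(\xi F;x,\rho^i\ell(Q))\ge K_0^{-1}\|\xi F\|_Q-\rho^m\tag{5.3}$$
for all $\xi\in B^*$, $1\le i\le m$ and $x\in B(z_Q,\frac32\ell(Q))$.

We first show that the measures of the remaining cubes of $\mathcal D(R)$ sum to at most $C(m)\mu(R)$. The first condition is handled by Theorem 1.2. For the second, apply Proposition 5.1 with $\eta:=\rho^{2m}/11$. Then apply Theorem 1.4 to each $\xi_aF$ on $R_a$, with $n=1$ and $\delta=\eta$. Outside all the exceptional families, (1.6) gives
$$\operatorname{sl}(\xi_aF;x,\rho^i\ell(Q))\ge K_0^{-1}\|\xi_aF\|_Q-\eta.$$
Replacing $\xi_a$ by $\xi$ changes the left side by at most $8\eta\rho^{-m}$ and the right side by at most $2\eta$. This proves (5.3).

Now fix $\varepsilon'>0$. We claim that, for some $m$ depending only on $\varepsilon'$ and the data, each $m$-good cube admits an affine subspace $V\ni z_Q$ of dimension at most $N$ with two properties:

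- $B_Q$ lies within $\varepsilon'\ell(Q)$ of $V$;
- the ball of radius $\frac32\ell(Q)$ about $z_Q$ in $V$ lies within $\varepsilon'\ell(Q)$ of $X$.

Otherwise take counterexamples with $m\to\infty$, normalized so that $z_Q=0$ and $\ell(Q)=1$. Each $B_Q$ lies within $2\rho^m$ of a linear subspace $W_m$ of dimension at most $N$. After passing to a subsequence, we can identify all $W_m$ with one space $\mathbf R^k$ so that their norms converge to a norm. Replace each point of $B_Q$ by a nearest point of $W_m$. A further subsequence of these sets converges in the Hausdorff distance to a compact set $E\ni0$.

Functionals on $W_m$ extend with the same norm by the Hahn–Banach theorem. So (5.3) passes to the limit, and in the metric space $E$
$$\operatorname{sl}(\xi;x,\rho^i)\ge\frac{\operatorname{osc}(\xi,E)}{4K_0}$$
for every linear functional $\xi$, every $i\ge1$ and every $x\in E$ with $\|x\|<3/2$.

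Put $V:=\operatorname{span}E$. Then $\operatorname{osc}(\cdot,E)$ is a norm on $V^*$. Apply Lemma 3.3 to linear coordinates on $V$ and let $t=\rho^i\to0$. It follows that $E$ contains a neighborhood in $V$ of each of its points of norm less than $3/2$. By connectedness, $E$ contains the whole ball of radius $3/2$ in $V$. For large $m$, the subspace $V\subset W_m$ therefore has both properties, a contradiction.

Given $(x,r)$, take $Q\ni x$ with $\rho\ell(Q)/2<r\le\ell(Q)/2$. If $Q$ is $m$-good, then $b\beta(x,r)\le4\varepsilon'/\rho$. For $x\in B(z,r_0)$ and $r\le r_0$, these cubes lie under boundedly many cubes of size comparable to $r_0$. Choosing $\varepsilon':=\rho\varepsilon/4$, we obtain (1.3).

Finally, let $\mu$ be Ahlfors $s$-regular. Suppose that $r<\operatorname{diam}X$ and that a $k$-dimensional $V$ realizes $b\beta(x,r)<\varepsilon$. Counting separated points at a scale comparable to $\varepsilon r$ shows that $\varepsilon^{-s}$ and $\varepsilon^{-k}$ are comparable. For small $\varepsilon$ this forces $k=s$. Such pairs $(x,r)$ exist by (1.3), so $s$ is an integer.

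Thus, for every small $\varepsilon$, outside a Carleson set of pairs $(x,r)$, the ball $B(x,r)$ is within Gromov–Hausdorff distance $C\varepsilon r$ of a ball in an $s$-dimensional normed space. This is the bilateral weak geometric lemma. By the theorem of Bate, Hyde and Schul [BHS] (of David and Semmes [DS] for $Y=\mathbf R^n$), an Ahlfors $s$-regular space with this property is uniformly rectifiable, that is, it has big pieces of Lipschitz images of subsets of $\mathbf R^s$. $\Box$
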